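\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{corm}[main]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\sph}{\mathbf{S}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\vep}{\varepsilon}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}
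\def\x{\times}
\def\<{\langle}
\def\>{\rangle}

\begin{document}

\title[Torus actions of maximal rank]{Torus actions of maximal rank on non-negatively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M^n$ be a closed, simply connected Riemannian manifold with non-negative sectional curvature. We show that a torus acting effectively and isometrically on $M^n$ has rank at most $\lfloor 2n/3\rfloor$. Every action of this rank is equivariantly diffeomorphic to a linear action on a torus quotient of a product of spheres, and hence to an isometric action on a normal biquotient. This proves the Maximal Symmetry Rank Conjecture in all dimensions.
\end{abstract}

\maketitle

The \emph{symmetry rank} of a closed Riemannian manifold is the rank of its isometry group. In positive (sectional) curvature, Grove and Searle \cite{GS} found its largest possible value and the manifolds which attain it. For simply connected $n$-manifolds with non-negative curvature, products of three-spheres show that it can be as large as $2n/3$. Galaz-Garc\'ia and Searle \cite{GGS} conjectured that this is the maximum, and Escher and Searle \cite{ES} sharpened the conjecture to include an equivariant classification in the case of equality. The resulting statement is known as the \emph{Maximal Symmetry Rank Conjecture}.

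The bound was proven for $n\le 9$ in \cite{GGS}, where the extremal manifolds with $n\le 6$ were also determined. For $n\in\{4,5,6\}$, Galaz-Garc\'ia and Kerin \cite{GK} showed that all smooth, effective $\T^{n-2}$ actions on these manifolds are equivalent to isometric actions on \emph{normal biquotients}, that is, on quotients of compact Lie groups with bi-invariant metrics by free two-sided actions. Escher and Searle \cite{ES} obtained the equivariant classification for $n\le 9$ and the bound for $n\le 12$. Bartel \cite{Bar} has recently carried several of the low-dimensional results over to almost non-negative curvature.

In higher dimensions an additional hypothesis has been needed. The conjecture holds if the action is \emph{isotropy-maximal}, meaning that the dimension of some isotropy group equals the cohomogeneity, or if it falls short of this by one (see \cite{ES}, which builds on \cite{Wi1}, and \cite{DES}). For rationally elliptic manifolds, the bound and a rational classification are due to Galaz-Garc\'ia, Kerin and Radeschi \cite{GKR}.

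This article removes all such restrictions. To state the result, let $\mathcal Z$ be a product of spheres and $\T_{\mathcal Z}$ a maximal torus in the product of their orthogonal groups. If a subtorus $\T^m$ acts freely, the action of $\T_{\mathcal Z}/\T^m$ on $\mathcal Z/\T^m$ is called \emph{linear}. Equivariance is understood up to an isomorphism of tori, and $\prod\sph^3$ denotes a possibly empty product.

\begin{main}\label{A}
Let $\T^k$ act effectively and isometrically on a closed, simply connected Riemannian manifold $M^n$, $n\ge2$, with non-negative curvature. Then $k\le\lfloor 2n/3\rfloor$. If equality holds, the action is equivariantly diffeomorphic to a linear action on
\begin{itemize}
\item[(a)] $\prod\sph^3$, if $n\equiv0 \pmod 3$;
\item[(b)] $\sph^5\x\prod\sph^3$ or $(\prod\sph^3)/\sph^1$, if $n\equiv2\pmod 3$;
\item[(c)] $X\x\prod\sph^3$ with $X\in\{\sph^4,\sph^7,\sph^5\x\sph^5\}$, $(\sph^5\x\prod\sph^3)/\sph^1$ or $(\prod\sph^3)/\T^2$, if $n\equiv1\pmod 3$.
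\end{itemize}
\end{main}

Writing each sphere as $\mathrm{SO}(l+1)/\mathrm{SO}(l)$ extends the conclusion of \cite{GK}, for isometric actions, to every dimension. For arbitrary smooth actions this extension is false once $n\ge10$ (Remark \ref{R:smooth}).

\begin{corm}\label{B}
Every effective, isometric action of $\T^{\lfloor 2n/3\rfloor}$ on a closed, simply connected, non-negatively curved $n$-manifold is equivariantly diffeomorphic to an isometric action on a normal biquotient.
\end{corm}

The starting point is that torus orbits are flat, so their extrinsic curvature is non-positive. In positive curvature this gives a local proof of the Grove--Searle bound, an idea due to Wilking (cf.\ \cite{GG}, \cite{Mou}). We combine it with Florit's estimate \cite{Fl} for the relative nullity of a submanifold with non-positive extrinsic curvature. The estimate cannot detect Killing fields which are parallel on an open set. Such sets turn out to be convex, and the distance functions to their boundaries supply the missing part of the second fundamental form. For the classification, we determine the forms for which Florit's estimate is almost sharp, extending work of Florit and Zheng \cite{FZ1,FZ2}. We deduce that some circle has a fixed-point set of codimension two. By induction the action is then isotropy-maximal, and \cite{ES} applies.

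Sections \ref{S:prelim} and \ref{S:forms} contain the geometric and algebraic preliminaries. Locally parallel Killing fields are studied in Section \ref{S:parallel}, and the bound is proven in Section \ref{S:bound}. Section \ref{S:defect} treats the algebra of the extremal case. The fixed-point set of codimension two is found in Sections \ref{S:dist}--\ref{S:rest}, and Section \ref{S:class} completes the proof of Theorem \ref{A}.

\section{Notation and basic identities}\label{S:prelim}

Throughout, $M$ and $\T=\T^k$ are as in Theorem \ref{A}, and $d=n-k$. Note that $M$ has no non-zero parallel vector field. Elements of the Lie algebra $\ft$ are regarded as Killing fields, and $A_V=\nabla V$. The expression $\<A_UV,W\>$ is symmetric in $U,V$ and skew in $V,W$, so it vanishes. Thus
\[
\alpha(V,W):=A_VW=-\tfrac12\nabla\<V,W\>
\]
is a symmetric form with values normal to the orbits. For any symmetric form we abbreviate $\alpha(V,V)$ to $\alpha(V)$. Commuting Killing fields satisfy
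\begin{gather}
\nabla_EA_V=R(E,V),\qquad \nabla_E\,\alpha(V,W)=R(E,V)W+A_VA_WE,\qquad R(V,W)=[A_V,A_W],\label{E:kill}\\
\<R(V,W)W,V\>=|\alpha(V,W)|^2-\<\alpha(V),\alpha(W)\>.\label{E:gauss}
\end{gather}
Since the curvature is non-negative,
\begin{equation}\label{E:zero}
\<R(E,F)F,E\>=0\ \Rightarrow\ R(E,F)F=0,\qquad\quad \mathrm{Ric}(E,E)=0\ \Rightarrow\ R(E,\cdot)=0.
\end{equation}
The second implication follows from the first by polarization and the Bianchi identity.

Let $M_0$ be the open, dense set of points with finite isotropy. There $TM=\VV\oplus\HH$, where $\VV\cong\ft$ is tangent to the orbits and $\dim\HH=d$. Locally, the orbits in $M_0$ are the fibres of a Riemannian submersion onto a \emph{local quotient}. Covariant derivatives of invariant horizontal forms and distributions are taken in these quotients. Let $G$ be the inner product on $\ft$ induced at each point, $\theta$ the $\ft$-valued connection form with kernel $\HH$, and $\Omega=d\theta$. The horizontal part $\omega_V\in\so(\HH)\cong\Lambda^2\HH$ of $A_V$ satisfies
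\[
\<\omega_VX,Y\>=\tfrac12\,G(V,\Omega(X,Y)).
\]
For $X\in\HH$, we have $A_VX=0$ if and only if $\omega_VX=0$ and $X\perp\alpha(V,\ft)$. The \emph{support} of a family of skew maps is the sum of their images.

Call a geodesic \emph{short} if its length is below a sufficiently small constant depending on $M$. We use Berger's comparison theorem in the following form.

\begin{lem}\label{L:berger}
Let $J$ be a Jacobi field along a short geodesic, with $J'(0)=0$. Then $\<J',J\>(t)\le0$ for $t\geq0$. If equality holds, then $J$ is parallel on $[0,t]$.
\end{lem}

\begin{proof}
We have $J'=SJ$, where $S$ is symmetric, $S(0)=0$ and $S'=-S^2-R\le0$. Thus $S(t)\le S(s)\le0$ for $s\le t$ in a parallel frame. In the case of equality, the parallel extension of $J(t)$ lies in $\ker S$ on $[0,t]$, so it coincides with $J$.
\end{proof}

\section{Admissible bilinear forms}\label{S:forms}

In this section $\ft$ is any vector space of dimension $k$, and $\HH$ is a Euclidean space of dimension $d$. A symmetric bilinear form $\beta:\ft\x\ft\to\HH$ is \emph{admissible} if
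\[
K_\beta(V,W):=|\beta(V,W)|^2-\<\beta(V),\beta(W)\>\ge0\quad\text{for all }V,W.
\]
Its \emph{defect} is $\delta=2d-k$. For subspaces $\fa,\fb$, let $\beta(\fa,\fb)$ be the span of the corresponding values and $\fa^\circ=\{W\mid\beta(W,\fa)=0\}$ the annihilator of $\fa$. The form is \emph{non-degenerate} if $\ker\beta=\ft^\circ$ is zero. A vector or subspace $\fa$ is \emph{asymptotic} if $\beta(\fa,\fa)=0$. The \emph{rank} of a vector $Z$ is $\dim\beta(Z,\ft)$.

Two classical facts will be used. The first is Otsuki's lemma: if $\beta$ is admissible and $k>d$, there is a non-zero asymptotic vector. Indeed, $\beta$ has a non-trivial complex zero $V+iW$, and then $\beta(V)=\beta(W)$ and $K_\beta(V,W)=-|\beta(V)|^2$. The second is Moore's lemma \cite{Mo}: if $\phi$ is any bilinear map, $\phi(Y,\cdot)$ has maximal rank and $\phi(Y,Z)=0$, then the image of $\phi(\cdot,Z)$ lies in that of $\phi(Y,\cdot)$.

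We also record two direct computations. For $\xi\in\ft^*$ and $N\in\HH$,
\begin{equation}\label{E:add}
K_{\beta+\xi^2N}(V,W)=K_\beta(V,W)-\big\<\beta\big(\xi(V)W-\xi(W)V\big),N\big\>.
\end{equation}
For an endomorphism $P$ of a Euclidean space, set $F_P(w,w')=|Pw+w'|^2-4\<w,Pw'\>$. As $w$ runs through an orthonormal basis,
\begin{equation}\label{E:trace}
\textstyle\sum_wF_P\big(w,(2P^t-P)w\big)=-2|P-P^t|^2.
\end{equation}

\begin{lem}\label{L:pair}
Let $\beta$ be admissible, $\fa$ an asymptotic subspace and $\fw$ any subspace. Let $\phi:\bar\fw\x\bar\fa\to B=\beta(\fw,\fa)$ be the restriction of $\beta$, with its left and right kernels divided out.
\begin{itemize}
\item[(a)] If $Z$ is asymptotic, then $\beta(Z^\circ,Z^\circ)\perp\beta(Z,\ft)$.
\item[(b)] For generic $Y$ and $Z$, the maps $\phi(Y,\cdot)$ and $\phi(\cdot,Z)$ are injective.
\item[(c)] If $\bar\fw$ or $\bar\fa$ has dimension $\dim B$, then $\phi(Y,Z)=\sum y_i(Y)\ell_i(Z)X_i$ for an orthonormal basis $X_i$ of $B$ and non-zero linear forms $y_i$, $\ell_i$, which span the duals of $\bar\fw$, $\bar\fa$.
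\end{itemize}
\end{lem}

\begin{proof}
For $Y\in Z^\circ$ we have $K_\beta(Z+tW,Y)=-2t\<\beta(Z,W),\beta(Y)\>+O(t^2)$, which gives (a). In particular, if $\phi(Y,Z)=0$, the images of $\phi(Y,\cdot)$ and $\phi(\cdot,Z)$ are orthogonal. Now (b) follows from Moore's lemma.

The leading coefficient of $K_\beta(Y+tZ,Y'+tZ')$ gives
\begin{equation}\label{E:sub}
4\<\phi(Y,Z),\phi(Y',Z')\>\le|\phi(Y,Z')+\phi(Y',Z)|^2 .
\end{equation}
This is symmetric in the two factors, so in (c) we may suppose that $\phi(\cdot,Z_0)$ is an isomorphism for some $Z_0$. Put $P_Z=\phi(\cdot,Z)\phi(\cdot,Z_0)^{-1}$. By \eqref{E:sub}, $F_{P_Z}\ge0$, so $P_Z$ is symmetric by \eqref{E:trace}. For the same reason $P_ZP_{Z_1}^{-1}$ is symmetric for all $Z_1$ near $Z_0$. Hence the $P_Z$ commute and can be diagonalized simultaneously.
\end{proof}

\begin{prop}[cf.\ \cite{Fl,FZ1}]\label{P:florit}
If $\beta$ is admissible and non-degenerate, then $\delta\ge0$. If $\delta=0$, then $\beta=\sum x_iy_iX_i$ for coordinates $x_i,y_i$ on $\ft$ and an orthonormal basis $X_i$ of $\HH$.
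\end{prop}

\begin{proof}
Let $\fa$ be a maximal asymptotic subspace, and put
\[
a=\dim\fa,\quad b=\dim\ft/\fa^\circ,\quad u=\dim\fa^\circ/\fa,\quad m=\dim\beta(\fa,\ft),\quad e=d-m .
\]
Lemma \ref{L:pair}(b) gives $a,b\le m$. The form induced on $\fa^\circ/\fa$ has no non-zero asymptotic vector, and its values are normal to $\beta(\fa,\ft)$. So $u\le e$ by Otsuki's lemma, and
\begin{equation}\label{E:defect}
\delta=(m-a)+(m-b)+(e-u)+e
\end{equation}
is a sum of non-negative terms. If $\delta=0$, then Lemma \ref{L:pair}(c) yields $Z_i\in\fa$ with $\beta(Z_i,\ft)=\R X_i$ for $i=1,\dots,d$. The quadratic form $\<\beta,X_i\>$ vanishes on the hyperplane $Z_i^\circ$, so it factors. The $2d$ factors are independent because $\beta$ is non-degenerate.
\end{proof}

\section{Locally parallel Killing fields}\label{S:parallel}

For a Killing field $W$, possibly only locally defined, let $C_W$ be the interior of $\{A_W=0\}$.

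\begin{lem}\label{L:cone}
Let $c:[0,1]\to M$ be a geodesic with $c(0)\in C_W$. Suppose either that $c$ is short and $\alpha(W)=0$ at $c(1)$, or that $W$ is parallel along $c$. Then $c([0,1))\subset C_W$, and so $A_W=0$ at $c(1)$.
\end{lem}

\begin{proof}
In the first case, Lemma \ref{L:berger} shows that $W$ is parallel along the short geodesics from points near $c(0)$ to $c(1)$. Hence $|W|$ is constant, and $\alpha(W)=0$, on the open cone which they sweep out. The same argument at any point of this cone shows that $A_W$ kills an open set of vectors there, so it vanishes.

In the second case, $R(W,\dot c)\dot c=0$, so $\alpha(W)$ is parallel along $c$ by \eqref{E:kill} and \eqref{E:zero}. It therefore vanishes, and the first case applies to successive short pieces of $c$.
\end{proof}

In particular, for $0\ne V\in\ft$, the set $C_V\ne M$ meets every small ball in a convex set. By \cite[Theorem 1.10]{CG}, the $\T$-invariant function $\rho_V=\operatorname{dist}(\cdot,\partial C_V)$ is concave on $C_V$.

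Recall that the gradient flow of a concave function $f$ does not increase distances \cite{Pe}. Moreover, $\nabla f$ is differentiable almost everywhere, with a symmetric derivative $H\le0$ \cite{Ba}. If $f$ is $\T$-invariant, differentiating $\<\nabla f,W\>=0$ gives $HW=A_W\nabla f$ for $W\in\ft$. At such points, therefore,
\begin{equation}\label{E:concave}
\<\alpha(W),\nabla f\>=-\<HW,W\>\ge0,\quad\text{with equality only if }A_W\nabla f=0 .
\end{equation}

\begin{lem}\label{L:foot}
Suppose that $\rho_V$ is differentiable at $x\in C_V$. Let $\gamma:[0,r]\to M$ be the unique shortest unit-speed geodesic from $x$ to $\partial C_V$, and let $\fg\supset\ft$ be an abelian algebra of Killing fields defined near $\gamma$.
\begin{itemize}
\item[(a)] For $W\in\fg$, the length $|W|$ is non-decreasing along $\gamma$. If $A_W\dot\gamma(0)=0$, then $W$ is parallel along $\gamma$.
\item[(b)] Among the fields in $\fg$ which are parallel near $x$, those which are parallel near all of $\gamma$ form a hyperplane.
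\item[(c)] If $f$ is $\T$-invariant and concave near $\gamma$, and differentiable at $x$, then $\<\nabla f,\dot\gamma(0)\>\ge0$.
\end{itemize}
\end{lem}

\begin{proof}
The local flows of $\fg$ preserve $C_V$, and shortest geodesics to $\partial C_V$ which start near $\gamma$ stay near $\gamma$. So these flows preserve $\rho_V$ near $\gamma$ and commute with its gradient flow. Hence $|W|$ does not increase along gradient curves. One of these is $\gamma$ reversed, and (a) follows with Lemma \ref{L:berger}.

Let $\fn\subset\fg$ consist of the fields parallel near $x$, and let $p=\gamma(r)$. For $W\in\fn$, part (a) and Lemma \ref{L:cone} give $\gamma([0,r))\subset C_W$. Thus $|W|\le|W(x)|$ near $p$, by Lemma \ref{L:berger}. On the other hand, gradient curves starting in $C_V$ near $p$ pass close to $x$. So $|W|$ is constant on $C_V$ near $p$, and $W$ is parallel there by Lemma \ref{L:cone}.

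Now $C_V$ contains the open ball of radius $r$ about $x$. If $v\in T_pM$ and $\<v,\dot\gamma(r)\>\<0$, then the geodesics with initial vector $v'$ close to $v$ therefore reach, in a short time, the region where all of $\fn$ is parallel. Lemma \ref{L:berger} gives $\<\alpha(W),v'\>\le0$ for all $W\in\fn$. Consequently:
\begin{equation}\label{E:narrow}
\text{the directions of the non-zero vectors $\alpha_q(W)$, $W\in\fn$, tend uniformly to $\dot\gamma(r)$ as $q\to p$.}
\end{equation}
Choose $q=\gamma(r+\vep)$ so that these directions make an angle less than $\arctan\frac12$ with a unit vector $u$. Suppose that $\alpha_q(W)\ne0$ for every non-zero $W$ in some plane in $\fn$. Then $\<\alpha_q,u\>$ is positive definite on this plane. An orthonormal basis $W,W'$ for it satisfies $|\alpha(W,W')|\le\frac12$ and $\<\alpha(W),\alpha(W')\>\ge\frac34$, contradicting \eqref{E:gauss}. So every plane in $\fn$ contains some $W\neq0$ with $\alpha_q(W)=0$, and then $p\in C_W$ by Lemma \ref{L:cone}. As $p\notin C_V$, this proves (b).

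For (c), choose $q_l\to p$ at which $A_V\ne0$ and \eqref{E:concave} holds. By Lemma \ref{L:cone}, $\alpha(V)\ne0$ at $q_l$. Let $w_l$ be its direction. Concavity gives $f(\exp(-\vep w_l))\le f(q_l)$, so $f(\gamma(r-\vep))\le f(\gamma(r))$ by \eqref{E:narrow}. Since $f\circ\gamma$ is concave, its initial derivative is non-negative.
\end{proof}

\begin{prop}\label{P:good}
Every non-empty open subset of $M_0$ contains a non-empty open set $U$ with the following properties. The dimension of $\ker\alpha$ and the subspace $\fn=\{V\in\ft\mid A_V(x)=0\}$ are independent of $x\in U$. Moreover, $\fn$ has a basis $V_1,\dots,V_\nu$ such that, at almost every $x\in U$, the shortest geodesics $\gamma_i$ to $\partial C_{V_i}$ and their initial vectors $N_i=-\nabla\rho_{V_i}$ satisfy:
\begin{itemize}
\item[(a)] $N_i$ is differentiable at $x$, and $\nabla N_i\ge0$;
\item[(b)] $\<\alpha(W),N_i\>\le0$ for all $W\in\ft$, with equality only if $A_WN_i=0$;
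\item[(c)] if $i<l$, then $V_l$ is parallel near $\gamma_i$, and $\<N_i,N_l\>\le0$.
\end{itemize}
\end{prop}

\begin{proof}
By semicontinuity, we may assume that $\ker\alpha$ and $\fn$ have constant dimension on a connected set $U$. Let $V:U\to\ft$ be a smooth section of $\fn$, with derivative $\dot V$ in a direction $E$. Then $R(E,V)+A_{\dot V}=0$, so $R(E,V)V=-A_V\dot V=0$. By \eqref{E:zero}, $R(E,V)=0$, that is, $\dot V\in\fn$. Thus $\fn$ is constant.

Choose $0\neq V_1\in\fn$ and a point of $U$ where $\rho_{V_1}$ is differentiable. By Lemma \ref{L:foot}(b), after shrinking $U$ about this point, a fixed hyperplane complementary to $V_1$ is parallel near all the geodesics $\gamma_1$. Choose $V_2$ in this hyperplane and continue. The inequalities follow from \eqref{E:concave} and Lemma \ref{L:foot}(c).
\end{proof}

Points $x$ as in the proposition will be called \emph{good}. They are dense in $M$.

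\section{The upper bound}\label{S:bound}

Extend the basis dual to $V_1,\dots,V_\nu$ to linear forms $\xi_i$ on $\ft$. At a good point, define
\begin{equation}\label{E:beta}
\beta=\alpha+\textstyle\sum_i\xi_i^2N_i .
\end{equation}
Since $\fn\subset\ker\alpha$, the space $\beta(W,\ft)$ is spanned by $\alpha(W,\ft)$ and the vectors $\xi_i(W)N_i$. In particular, $\ker\alpha=\fn\oplus\ker\beta$.

\begin{lem}\label{L:adm}
The form $\beta$ is admissible, and
\begin{equation}\label{E:Z}
\beta(V,W)=0\ \text{ and }\ \beta(V)\perp\beta(W)\quad\Longrightarrow\quad\omega_V\beta(W)=0 .
\end{equation}
\end{lem}

\begin{proof}
Put $U_i=\xi_i(V)W-\xi_i(W)V$. By \eqref{E:add},
\[
K_\beta(V,W)=K_\alpha(V,W)-\sum_i\<\alpha(U_i),N_i\>-\sum_{l<i}\xi_l(U_i)^2\<N_l,N_i\>,
\]
and every term on the right contributes non-negatively. If $K_\beta(V,W)=0$, then $R(V,W)W=0$ and $A_{U_i}N_i=0$. Hence
\[
A_V\beta(W)-A_W\beta(V,W)=R(V,W)W-\textstyle\sum_i\xi_i(W)A_{U_i}N_i=0.\qedhere
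\]
\end{proof}

\begin{thm}\label{T:bound}
We have $k\le2d$, that is, $k\le 2n/3$. If $k\ge2d-2$, then at each good point $\beta$ is non-degenerate and $\beta(\ft,\ft)$ has codimension at most one in $\HH$.
\end{thm}

\begin{proof}
Let $\mathcal C\subset\HH$ be the orthogonal complement of $\beta(\ft,\ft)$, and $c=\dim\mathcal C$. If $V\in\ker\alpha$, then $A_V$ kills $\VV$. It kills the $N_i$ by Proposition \ref{P:good}(b), and $A_V\alpha(W)=R(V,W)W=0$ by \eqref{E:gauss} and \eqref{E:zero}. So $A_V\in\so(\mathcal C)$.

Differentiating $\alpha(V,W)=0$ for sections $V,W$ of $\ker\alpha$ gives $R(V,E)W=A_VA_WE$. In particular, $\<R(E,V)V,E\>=|A_VE|^2$. Suppose that $A_VX=0$. Then $R(V,E)E=0$ for all $E$ in the span of $X$ and $W$, and polarization gives
\[
0=R(V,X)W+R(V,W)X=2A_VA_WX .
\]
Choose $X\in\mathcal C$ for which the map $W\mapsto A_WX$ on $\ker\alpha$ has maximal rank. If $V$ lies in its kernel, Moore's lemma and the last equation give $A_V^2=0$, so $V\in\fn$. The image is normal to $X$, whence $\dim\ker\beta\le\max(c-1,0)$. Proposition \ref{P:florit} now yields
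\[
k\le2(d-c)+\max(c-1,0),
\]
and all the claims follow.
\end{proof}

\section{Forms of small defect}\label{S:defect}

Since $2d-k=2n-3k$, actions of rank $\lfloor 2n/3\rfloor$ lead to forms with $\delta\le2$. We return to the setting of Section \ref{S:forms}.

A form is a \emph{sum}, with \emph{summands} $(\ft_i,\HH_i)$, if $\ft=\bigoplus\ft_i$, $\HH=\bigoplus\HH_i$ orthogonally, and $\beta(\ft_i,\ft)\subset\HH_i$. The \emph{size} of a summand is $(\dim\ft_i,\dim\HH_i)$. A non-degenerate admissible summand of size $(2,1)$ has the form $xyX$ and is called \emph{hyperbolic}. A form with no hyperbolic summand is \emph{reduced}.

We call $\beta$ \emph{standard} if $\HH$ is an orthogonal sum of lines and at most one plane, where the component of $\beta$ in each line is a product of two linear forms, and the component in the plane depends on at most three linear forms. We call $\beta$ \emph{exceptional} if $\HH$ is an orthogonal sum of two planes $\HH_1,\HH_2$ and, in coordinates $z_i\in\R$, $y_i\in\HH_i$ on $\ft$,
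\[
\beta=\big(z_1+P(y_2)\big)y_1+\big(z_2+Q(y_1)\big)y_2,
\]
where $P$ and $Q$ are isomorphisms onto the traceless symmetric endomorphisms of $\HH_1$ and $\HH_2$. For $\delta\le1$, the next lemma should be compared with \cite{FZ1,FZ2}.

\begin{lem}\label{L:structure}
Let $\beta$ be admissible and non-degenerate. If $\delta\le1$, then $\beta$ is standard. If $\delta=2$, $d\ge4$ and $\beta$ is reduced, then $\beta$ is standard, exceptional, or a sum of two summands of size $(3,2)$.
\end{lem}

\begin{proof}
We use induction on $\delta$, starting from Proposition \ref{P:florit}. Forms with $\delta=1$ and $d\le2$ are standard by definition. So we may assume that $\beta$ is reduced and $d\ge\delta+2$.

\step{Step 1: two reductions.}
Suppose that $\<\beta,X\>\le0$ for a unit vector $X$. By \eqref{E:add}, the form $\beta+t^2X$ on $\ft\oplus\R$ is admissible, and it has defect $\delta-1$. So it is standard, and so is its restriction $\beta$.

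Suppose that $Z$ is asymptotic and $\beta(Z,\ft)=\R X$. Then $\<\beta,X\>=xy$, where $\ker y=Z^\circ$ and $x(Z)=1$. Thus $\beta=xyX+\beta'$, where $\beta'$ is an $X^\perp$-valued form on $\ft/\R Z\cong\ker x$. It is admissible, being the restriction of $\beta$ to $\ker x$. A non-zero vector in its kernel would span a hyperbolic summand together with $Z$. So $\beta'$ is non-degenerate of defect $\delta-1$, and again $\beta$ is standard.

We may therefore assume that no component $\<\beta,X\>$ is semidefinite and that no asymptotic vector has rank one. By Lemma \ref{L:pair},
\begin{equation}\label{E:strict}
\dim\fa<\dim\beta(\fa,\ft)\quad\text{for every asymptotic subspace }\fa\ne0 .
\end{equation}
Let $\fa$ be a maximal asymptotic subspace. It is non-zero, as $k>d$. By \eqref{E:defect}, there are three possibilities, of which the last two require $\delta=2$:
\[
\text{(i) } b=d;\qquad\text{(ii) } e=0,\ a=b=d-1;\qquad\text{(iii) } e=u=1,\ b=m=a+1 .
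\]
In cases (i) and (iii), Lemma \ref{L:pair}(c) gives $\beta(Y,Z)=\sum_{i=1}^m y_i(Y)\ell_i(Z)X_i$ for $Z\in\fa$, with independent $y_i$. The $\ell_i$ satisfy $m-a$ independent linear relations. Each $\ell_i$ occurs in some relation, since otherwise $\fa$ would contain a vector of rank one. Write $q_i=\<\beta,X_i\>$.

\step{Step 2: we may assume that case \textup{(i)} holds.}
In case (iii), no two of the $\ell_i$ are proportional. Let $X_0$ be a unit normal to $\beta(\fa,\ft)$, let $Y_0\in\fa^\circ\setminus\fa$, and choose $Y_i$ with $y_l(Y_i)=\delta_{il}$. Lemma \ref{L:pair}(a), for a generic $Z\in\ker\ell_i$, shows that $\beta$ has values in $\R X_0+\R X_i$ on $\fa^\circ+\R Y_i$. After adding elements of $\fa$ to $Y_i$ and $Y_0$, the form $q_i$ vanishes on their span. By Otsuki's lemma, $Y_i$ can therefore be chosen asymptotic. Since $q_0$ is indefinite and its kernel contains $\fa$, some $Y_i$ is not in this kernel. The asymptotic subspace $\ker\ell_i+\R Y_i$ then pairs with $\ft$ onto all of $\HH$. A maximal one containing it has $e=0$, so it falls under (i) or (ii).

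In case (ii), it suffices to find an asymptotic vector of rank $d$. Since $d\le2(d-2)$, the pairing $\ft/\fa\x\fa\to\HH$ vanishes on a pair of non-zero complex vectors. We may take their real parts to be non-zero, and by \eqref{E:sub} it vanishes on these too. So there are non-zero $Z\in\fa$ with $Z^\circ\ne\fa$. For any such $Z$, put
\[
\fa'=\{Z'\in\fa\mid\beta(Z',Z^\circ)=0\},\qquad B_1=\beta(Z^\circ,\fa),\qquad B_2=\beta(\ft,\fa').
\]
Then $B_1\perp B_2$ and $\dim B_1\ge\dim\fa/\fa'$ by Lemma \ref{L:pair}, while $\dim B_2\ge\dim\fa'+1$ by \eqref{E:strict}. So equality holds in both, and $\HH=B_1\oplus B_2$. A generic $Y\in Z^\circ$ satisfies $\beta(Y)\in B_1=\beta(Y,\fa)$, and becomes asymptotic after adding an element of $\fa$. If $\beta(Z,\ft)=B_2$, then $Z+\vep Y$ is asymptotic of rank $d$ for small $\vep\neq0$. In particular, we are done if $\dim\fa'=1$.

If $\beta(Z,\ft)\ne B_2$, then $\dim Z^\circ/\fa\ge\dim B_1$, and Lemma \ref{L:pair}(c) gives $Y$ such that $\beta(Y,\fa)$ is a line $\R X$. Repeat the above with a generic $Z\in\fa\cap Y^\circ$. Then $\fa'=\fa\cap Y^\circ$, $B_2=X^\perp$, and $Y$ may be taken asymptotic. The asymptotic subspace $\fb=\fa'+\R Y$ has dimension $d-1$. By \eqref{E:strict} it is maximal, and we may assume that it falls under (ii). The hyperplane $\fw=\{W\mid\beta(W,Y)\perp X\}$ satisfies $\beta(\fw,\fb)\subset X^\perp$, and no non-zero vector of $\fb$ annihilates it. By Lemma \ref{L:pair}(c), some non-zero $Z_1\in\fb$ annihilates a hyperplane $\fw_1$ of $\fw$, so $Z_1^\circ\neq\fb$. A vector of $\fa'$ which annihilates $\fw_1$ also annihilates $\fa\not\subset\fw$, so it has rank at most one and is zero. Hence the subspace $\fb'\subset\fb$ associated with $Z_1$ is a line, and the previous paragraph applies to $\fb$.

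\step{Step 3: at most one pair of the $\ell_i$ is proportional.}
Suppose that $\ell_i$ is proportional to no other $\ell_l$. A generic $Z\in\ker\ell_i$ then has $\beta(Z,\ft)=X_i^\perp$, so $\beta$ has values in $\R X_i$ on $Z^\circ$. Choose $Z'\in\fa$ and an asymptotic $Y_i\in Z^\circ$ with $\beta(Y_i,Z')=X_i$, and let $\fw$ be the $q_i$-orthogonal complement of their span. For $Y$ in this span, define $P_Y$ on $X_i^\perp$ by $P_Y\beta(Z,W)=\beta(Y,W)$, $W\in\fw$. Lemma \ref{L:pair}(c) shows that $P_{Y_i}$ and $P_{Z'}$ are symmetric, hence so is every $P_Y$. Given $W\in\fw$, choose $W'\in\fw$ with $\beta(Z,W')=\beta(Y,W)$. As $F_P(w,Pw)=0$ for symmetric $P$,
\[
K_\beta(Z+\vep W,\,Y+\vep W')=-\vep^2q_i(W)\,q_i(Y)+O(\vep^3).
\]
Since $q_i(Y)$ takes both signs, $q_i$ vanishes on $\fw$. Thus $q_i=x_iy_i$, where $x_i|_\fa=2\ell_i$.

If no two of the $\ell_i$ are proportional, $\beta$ is therefore standard. Suppose that $\ell_1,\ell_2$ is the only proportional pair, so that $\delta=2$. Let $\beta_0$ be the component of $\beta$ in $\R X_1+\R X_2$. Then
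\[
K_\beta(V,W)=K_{\beta_0}(V,W)+\tfrac14\textstyle\sum_{i\ge3}t_i^2,\qquad t_i=x_i(V)y_i(W)-x_i(W)y_i(V).
\]
On $\ker\ell_1\subset\ker\beta_0$, the forms $\ell_3,\dots,\ell_d$ satisfy a single relation $\sum c_i\ell_i=0$, with at least two non-zero terms. Adding elements of $\ker\ell_1$ to $V$ and to $W$ moves $(t_i)$ parallel to the hyperplanes $\sum c_it_i/y_i(W)=0$ and $\sum c_it_i/y_i(V)=0$. For generic $V,W$ these are distinct, so all $t_i$ can be made zero. Hence $\beta_0$ is admissible. By Proposition \ref{P:florit}, it depends on at most three linear forms or equals $x_1'y_1'X_1'+x_2'y_2'X_2'$ in an orthonormal basis. In both cases $\beta$ is standard.

\step{Step 4: two proportional pairs.}
As every $\ell_i$ occurs in a relation, the only remaining case is that $d=4$ and the $\ell_i$ form two proportional pairs. Then $\fa$ has a basis $Z_1,Z_2$ for which the spaces $\HH_i=\beta(Z_i,\ft)$ are orthogonal planes. Use coordinates $y_i=2\beta(Z_i,\cdot)\in\HH_i$ and $z_i\in\R$, with $z_i(Z_l)=\delta_{il}$. The $\HH_i$-component of $\beta$ vanishes where $y_i=0$, so
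\[
\beta=S_1y_1+S_2y_2,\qquad S_1=z_1+C_1(y_1)+P(y_2),\quad S_2=z_2+C_2(y_2)+Q(y_1),
\]
with $C_i,P,Q$ linear and endomorphism-valued. We may take $C_i(y)$ symmetric: for symmetric-valued $C$, the assignment $C\mapsto C(y)y$ is an injective map between six-dimensional spaces. For $w,w'\in\HH_1$ and $y,y'\in\HH_2$,
\[
4K_\beta(Z_1+\vep w+\vep^2y',\ Z_2+\vep y+\vep^2w')=\vep^4\big(F_{P(y)}(w,w')+F_{Q(w)}(y,y')\big)+O(\vep^5).
\]
By \eqref{E:trace}, $P(y)$ and $Q(w)$ are symmetric as well. Marking the coordinates of a second vector by primes, we obtain
\[
K_\beta=\textstyle\sum_i\big(\tfrac14|S_iy_i'-S_i'y_i|^2+\<[S_i,S_i']y_i,y_i'\>\big).
\]
The commutator term equals $\sigma_iv_i$, where $v_i=\det(y_i,y_i')$, and $\sigma_i$ is the pull-back to $\HH_1\oplus\HH_2$ of an area form by the traceless part of $S_i$. If $v_1v_2\ne0$, the squares vanish for suitable $z_i,z_i'$. Hence $\sigma_1v_1+\sigma_2v_2\ge0$ everywhere.

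At a pair of non-zero vectors $w\in\HH_1$, $y\in\HH_2$, the functions $v_1,v_2$ vanish and have independent differentials, so $\sigma_i(w,y)=0$. Being decomposable, each $\sigma_i$ is therefore a multiple of $v_1$ or of $v_2$. If $\sigma_1=cv_2\neq0$, the inequality forces $\sigma_2=-cv_1$, and conversely. Then $\beta$ is exceptional. Otherwise, for each $i$, either $\sigma_i=0$ and $S_i$ is diagonal in a fixed orthonormal basis, or $\sigma_i=cv_i\ne0$ and $S_iy_i$ depends only on $y_i$ and $\operatorname{tr}S_i$. Then $\beta$ is standard or a sum of two summands of size $(3,2)$.
\end{proof}

Now let $\omega:\ft\to\so(\HH)$ be a linear map satisfying \eqref{E:Z}. For summands of the pair $(\beta,\omega)$ we require in addition that $\omega(\ft_i)\subset\so(\HH_i)$. Call $D\subset\HH$ \emph{balanced} if there is a subspace $\fk\subset\ft$ such that $\beta(\fk,\ft)\subset D$, $\omega(\fk)\subset\so(D)$, and the vectors $\beta(W)$, $W\in\fk$, generate $D$ as a convex cone. A sum of hyperbolic summands is balanced, and $\omega$ vanishes on it.

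\begin{prop}\label{P:types}
If $\beta$ is admissible and non-degenerate with $\delta\le2$, then $(\beta,\omega)$ has one of the following types.
\begin{itemize}
\item[(I)] In an orthonormal basis $X_1,\dots,X_{d-1},Y$, we have $\beta=\sum x_iy_iX_i$ and $\omega=\sum c_i\,X_i\wedge Y$. Here the $x_i,y_i$ are coordinates, $c_i\in\R x_i+\R y_i$, and at least three $c_i$ are non-zero.
\item[(II)] Either $\omega=0$, or the support of $\omega$ is a plane with balanced orthogonal complement.
\item[(III)] $(\beta,\omega)$ is a sum of hyperbolic summands and one summand $(\ft_0,\HH_0)$ with $\dim\HH_0\le3$.
\item[(IV)] $(\beta,\omega)$ is a sum of hyperbolic summands and two balanced summands $(\ft_1,\HH_1)$, $(\ft_2,\HH_2)$ of size $(3,2)$, on each of which $\omega\ne0$.
\end{itemize}
\end{prop}

\begin{proof}
If $\beta(\ft,\ft)\ne\HH$, then Proposition \ref{P:florit} and \eqref{E:Z} give the formulas in (I). The type is (III) if at most two $c_i$ are non-zero.

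So let $\beta(\ft,\ft)=\HH$. By \eqref{E:Z}, summands of $\beta$ are summands of $(\beta,\omega)$. Removing the hyperbolic ones, we may assume that $\beta$ is reduced and, since otherwise the type is (III), that $d\ge4$. We go through the cases of Lemma \ref{L:structure}.

\step{Two summands of size $(3,2)$.}
If one of them is not balanced, it has a component $\<\beta,X\>\le0$. Adding $t^2X$ to it gives a sum of two hyperbolic summands. The new basis vector has rank one, so it lies in one of these, and the other is then a summand of $\beta$. This is excluded, so the type is (II) or (IV).

\step{Standard forms.}
Write $\HH=\bigoplus\HH_i$ as in the definition. We may regard $\ft$ as the kernel of a surjection $\lambda:\bigoplus\ft_i\to\R^c$, $c\le2$, and $\beta$ as the restriction of a sum of \emph{blocks} $(\ft_i,\HH_i)$. These are hyperbolic, except for at most one block $\ft_0$ of size $(3,2)$. Since $\beta$ is reduced, $\lambda$ is non-zero on each hyperbolic block.

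If $\ft_0$ is absent and some non-zero combination of the components of $\lambda$ involves at most two blocks, use it to merge two blocks into one of size $(3,2)$. If $\ft_0$ is present, then $c=1$, and if $\lambda$ involves only two blocks we are in the previous case. So we may assume that every such combination involves at least three blocks. The subspaces $\fk_m=\{V\in\ft\mid V\text{ has no component in }\ft_m\}$ then satisfy $\fk_m+\fk_l=\ft$ for $m\ne l$. We claim that
\begin{equation}\label{E:claim}
\omega_V\HH_m=0\quad\text{for all }V\in\fk_m .
\end{equation}

Suppose first that $\ft_0$ is absent. If \eqref{E:claim} fails, extend a non-zero component of $V\mapsto\omega_VX_m$ from $\fk_m$ to a linear form $f$ on $\bigoplus_{l\ne m}\ft_l$. On this space $(\lambda,f)$ has rank $c+1$. It has rank at least $c$ if one further block is omitted, and at least one if two are omitted. By Rado's theorem on independent transversals \cite{Ra}, there are asymptotic vectors in $c+1$ distinct blocks $\ft_l$, $l\neq m$, with independent images. Their span contains some $V\in\fk_m$ with $f(V)\ne0$. Adding an element of this span to a vector of $\ft_m$ gives $W\in\ft$ with $\beta(W)=X_m$. As $\beta(V)=\beta(V,W)=0$, this contradicts \eqref{E:Z}.

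If $\ft_0$ is present, choose an asymptotic $e_l$ with $\lambda(e_l)=1$ in each hyperbolic block. For $l\ne0,m$, the vectors
\begin{equation}\label{E:test}
W=v-\lambda(v)e_l,\qquad v\in\ft_m,
\end{equation}
together with \eqref{E:Z}, prove \eqref{E:claim} for those $V$ whose $\ft_l$-component is a multiple of $e_l$. These $V$ span $\fk_m$ together with $\ft_l\cap\ft$. For $V\in\ft_l\cap\ft$, use a different hyperbolic block in place of $\ft_l$. If there is none, then $m\ne0$ and $\lambda(v_0)=1$ for some $v_0\in\ft_0$. In that case use $W=v-\lambda(v)v_0$, noting that $\omega_V\HH_0=0$ is already known.

By \eqref{E:claim}, $\<\omega\HH_m,\HH_l\>=0$ for $m\ne l$. So $\omega$ vanishes or has support $\HH_0$. The vectors \eqref{E:test} with $m\neq0$ show that $\HH_0^\perp$ is balanced, and the type is (II).

\step{Exceptional forms.}
Here $\ft$ is the sum of the asymptotic subspaces $\fa_1=\{z_1=0,\,y_2=0\}$ and $\fa_2=\{z_2=0,\,y_1=0\}$. Each line $\R w\subset\HH_1$ is an eigenline of $P(y)$ for a unique line $\R y\subset\HH_2$. This defines a map of projective lines of degree $\pm2$, and $Q$ defines one in the other direction. Their composition has degree $\pm4$, hence at least three fixed points. So there are pairs $(w_j,w_j')$, $j=1,2,3$, with pairwise independent $w_j$, such that $w_j$ is an eigenvector of $P(w_j')$ and $w_j'$ is an eigenvector of $Q(w_j)$.

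Choose $V_j\in\fa_1$ with $y_1=w_j$ and $(z_2+Q(w_j))w_j'=0$, and choose $W_j\in\fa_2$ symmetrically. Then $\beta(V_j,W_j)=0$, and $\beta(V_j,\fa_2)$ and $\beta(W_j,\fa_1)$ are orthogonal planes. By \eqref{E:Z}, $\omega_{V_j}$ kills the second plane. The first meets $\HH_1$ in $\R w_j$, and projects onto the line normal to $w_j'$ in $\HH_2$. So the $\HH_1\otimes\HH_2$ part of $\omega_{V_j}$ is $w_j\otimes u_j$ with $u_j\perp w_j'$, and $\omega_{V_j}=0$ if $u_j=0$.

By \eqref{E:Z}, this part of $\omega$ vanishes on the $z_2$-axis, so on $\fa_1$ it is a linear function of $y_1$. The linear relation among the $w_j$ therefore gives $u_1=u_2=u_3$. The $w_j'$ are not all proportional, as $P(w_1')$ has only two eigenlines. Hence $u_j=0$. The $V_j$ represent three distinct points of the smooth conic $\det(z_2+Q(y_1))=0$, so they span $\fa_1$. Thus $\omega$ vanishes on $\fa_1$, and likewise on $\fa_2$.
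\end{proof}

\section{Parallel distributions on the orbit space}\label{S:dist}

This and the next two sections prove the following result.

\begin{thm}\label{T:codim}
If $d\ge4$ and $k\ge2d-2$, then some circle in $\T$ has a fixed-point component of codimension two.
\end{thm}

Until the end of Section \ref{S:rest}, suppose that $d\ge4$, $k\ge2d-2$ and no such circle exists. By Lemma \ref{L:adm} and Theorem \ref{T:bound}, Proposition \ref{P:types} applies at every good point.

We need to differentiate the subspaces occurring there. In a smooth frame over a set $U$ as in Proposition \ref{P:good}, they can be chosen as semialgebraic functions of $(\beta,\omega)$. Such functions are smooth on each stratum of a finite stratification \cite{BCR}. Almost every good point $x$ is a density point of the set where $(\beta,\omega)$ lies in the same stratum as at $x$. From now on only such points are called good. Relative to that set the subspaces are differentiable at $x$, and identities between their sections may be differentiated there in every direction.

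For $W\in\ft$, define a symmetric operator $Q_W\ge0$ on $T_xM$ by
\[
Q_WE=R(E,W)W+\textstyle\sum_i\xi_i(W)^2\nabla_EN_i .
\]

\begin{lem}\label{L:diff}
Let $\fk\subset\ft$ be a field of subspaces and $F$ a vector field, both differentiable in the above sense, with $A_WF=0$ and $F\perp\beta(W,\ft)$ for all $W\in\fk$. Then, for $W\in\fk$ and $E\in T_xM$,
\begin{equation}\label{E:diff}
\<Q_WF,E\>=-\<\beta(W),\nabla_EF\>.
\end{equation}
If the convex cone generated by these $\beta(W)$ is a linear subspace, both sides vanish. In particular, balanced subspaces are parallel to first order at $x$.
\end{lem}

\begin{proof}
Equation \eqref{E:diff} is the derivative of $\<\beta(W),F\>=0$, by \eqref{E:kill}. If the cone is a subspace, each $\beta(W)$ is a term in a vanishing sum $\sum\beta(W_l)$ with $W_l\in\fk$. Then $\sum\<Q_{W_l}F,F\>=0$, so $Q_WF=0$.
\end{proof}

\begin{lem}\label{L:geod}
Let $\gamma$ be a horizontal geodesic through a good point $\gamma(0)$. Suppose that $\Omega$ is bounded along $\gamma$ and $\Omega(\dot\gamma,\cdot)=0$ for as long as $\gamma$ stays in $M_0$, in both directions. Then $\dot\gamma(0)\perp\beta(\ft,\ft)$.
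\end{lem}

\begin{proof}
Suppose that $\gamma$ first leaves $M_0$ at $p$. Let $\ft_p$ be the isotropy algebra, $s=\dim\ft_p$, and let $\C^c\subset T_pM$ be the sum of its non-trivial weight spaces. The vertical spaces along $\gamma$ converge to $T_p(\T p)\oplus A_{\ft_p}\dot\gamma$. So the limit of the horizontal spaces meets $\C^c$ in dimension $2c-s$. For $V\in\ft_p$ we have $\omega_V\to0$, since $\Omega$ is bounded. This intersection is therefore isotropic for $A_V$, which is non-degenerate on $\C^c$ if $V$ is generic. Hence $c\le s$. As the action is effective, the weights form a basis of $\ft_p^*$. All but one of them vanish on a circle, which then fixes a submanifold of codimension two, contrary to our assumption.

So $\gamma(\R)\subset M_0$. As $A_W\dot\gamma$ is vertical, $\VV$ is parallel along $\gamma$. The symmetric operator $S:W\mapsto A_W\dot\gamma$ on $\VV$ satisfies $S'+S^2\le0$ on all of $\R$, and so it vanishes. Thus $\dot\gamma\perp\alpha(\ft,\ft)$, and $\gamma$ stays in $C_{V_i}$ by Lemma \ref{L:cone}. The positive concave function $\rho_{V_i}\circ\gamma$ is constant, so $\dot\gamma(0)\perp N_i$.
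\end{proof}

\begin{rem}\label{R:leaves}
Let $\Delta$ be a parallel horizontal distribution on an open set $O\subset M_0$, with $\Omega(\Delta,\cdot)=0$. The local quotients are then Riemannian products, and the closed form $\Omega$ is pulled back from the factor normal to $\Delta$. So $\Omega$ and $\nabla\Omega$ are parallel along geodesics tangent to $\Delta$. If $O$ is defined by an orthogonally invariant condition on the values of $\Omega$ and $\nabla\Omega$, these geodesics cannot leave $O$ within $M_0$. Lemma \ref{L:geod} then gives $\Delta\perp\beta(\ft,\ft)$ at good points.
\end{rem}

\section{Points of type (I)}\label{S:typeI}

Points of type (I) occur on $\sph^1\x\prod\sph^3$, for generic subtori of codimension one in the maximal torus. To exclude them we find a local parallel field outside $\ft$, and treat it like the $V_i$.

Call a unit vector $e$ \emph{cylindrical} if it is the image of $\partial_s$ under a local isometry from a Riemannian product $\R\x B$ to $M$. Such a vector extends to a local parallel field of cylindrical vectors. These local sections make the set of cylindrical vectors into a manifold locally isometric to $M$, on which the geodesic flow acts by isometries. We will use the fact that recurrent points of a flow lift to recurrent points of any compact group extension \cite[Theorem 1.4]{Fu}.

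\begin{lem}\label{L:cyl}
Let $\OO$ be a component of this manifold containing a vector which is recurrent under the geodesic flow. Then $\OO$ is incomplete, and the distance to its metric boundary is concave.
\end{lem}

\begin{proof}
If $\OO$ were complete, it would cover $M$ and give a global parallel field.

Let $P$ be a parallel field along a geodesic $c:[0,1]\to M$, with $P(0)\in\OO$. Suppose that $\Gamma(s,t)=\exp sP(t)$ is a flat strip, meaning that $\partial_s\Gamma$ and $\partial_t\Gamma$ are parallel. We claim that $P|_{[0,1)}$ is a curve in $\OO$.

Suppose that it first leaves $\OO$ at $t_0<1$. By sliding along the strip, we may assume that $P\perp\dot c$. For small $\vep$, let $\ell(s)=\Gamma(s,t_0+\vep)$, and let $v_0$ be the parallel field along $\ell$ with $\exp v_0(s)=\Gamma(s,t_0-\vep)$. Let $v$ be a parallel normal field close to $v_0$. The curve $\exp v(s)$ stays uniformly close to $\exp v_0(s)$. It therefore lifts to the product $\R\x B$ belonging to $P(t_0-\vep)$, with first coordinate $s+O(1)$. Its speed $\sigma(s)$ is at most one by Lemma \ref{L:berger}, so $1-\sigma$ is integrable.

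Frames over the given recurrent vector are recurrent under parallel transport. The flow carries a path in $\OO$, followed by a segment of the strip, to paths with the same development in such a frame. Hence $\dot\ell$ is recurrent, and so is $(\dot\ell,v)$. As $\sigma$ is a continuous function of $(\dot\ell,v)$, it follows that $\sigma\equiv1$.

By Lemma \ref{L:berger}, the Jacobi fields $\partial_s\exp(tv(s))$ are parallel in $t$. On the open set swept out by these geodesics for $0<t<1$, the metric in Fermi coordinates about $\ell$ is therefore $ds^2+g_s$. The shape operators of the slices satisfy $S'+S^2\le0$ for all $s\in\R$, so they vanish and $g_s$ is constant. This open set contains $c(t_0)$, which proves the claim.

Let $\tilde B$ be a component of the preimage in $\OO$ of a small ball in $M$. The set of points of $\tilde B$ joined to a given one by a geodesic in $\tilde B$ is open. It is closed by the claim, since limits of flat strips are flat. So $\tilde B$ maps isometrically onto a convex subset of the ball. Thus the completion of $\OO$ is locally a closed convex set, and the proof of \cite[Theorem 1.10]{CG} applies (cf.\ \cite{Pe}).
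\end{proof}

\begin{prop}\label{P:typeI}
No good point has type \textup{(I)}.
\end{prop}

\begin{proof}
Let $O\subset M_0$ be the open set where the $\omega_V$ do not all commute, and $O_4\subset O$ the open subset where their support has dimension at least four. The good points of $O_4$ are exactly those of type (I). The other good points of $O$ have type (III), with support $\HH_0$. Suppose that $O_4\ne\emptyset$.

\step{Step 1: a parallel field.}
By continuity, at each point of $\overline{O_4}\cap O$ there is a unit vector $Y$ with
\begin{equation}\label{E:Y}
\omega(\ft)\subset\HH\wedge Y .
\end{equation}
On any open subset of $O$ where such vectors exist, $Y$ is unique up to sign and smooth. Let $\mathcal K=\{F\in\VV+\R Y\mid A_WF=0\text{ for all }W\in\ft\}$. At a point of type (I) there is $V\in\ft$ with $\beta(W,V)=-\omega_WY$ for all $W$. Taking $W=V_i$ shows that $\xi_i(V)=0$, so $Y+V\in\mathcal K$. Moreover, $\mathcal K\cap\VV=\ker\alpha=\fn$.

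On the open, dense subset of $O_4$ where $\dim\mathcal K$ and $\dim\fn$ are locally constant, we thus have $\mathcal K=\fn\oplus\R E_0$, where $E_0\perp\fn$ is a smooth invariant unit field, defined up to sign. Lemma \ref{L:diff} with $\fk=\ft$ shows that $\nabla E_0$ has values in $\VV+\R Y$ and that $R(E_0,W)W=0$. Hence $R(E_0,W)E_0=0$. Differentiating $A_WE_0=0$ gives
\begin{equation}\label{E:E0}
R(F,W)E_0+A_W\nabla_FE_0=0 .
\end{equation}
Since $\nabla E_0\perp\mathcal K$, taking $F=E_0$ shows that $\nabla_{E_0}E_0=0$. Also $\nabla_WE_0=A_WE_0=0$. Thus $(\nabla E_0)^2=0$, and the trace of the Riccati equation gives $\mathrm{Ric}(E_0,E_0)=0$. By \eqref{E:zero} and \eqref{E:E0}, $E_0$ is parallel.

\step{Step 2: an additional Killing field on $O$.}
On $O\setminus\overline{O_4}$ the support $\HH_0$ of $\omega$ has dimension three. Its complement $\Delta\neq0$ is parallel by Lemma \ref{L:diff}. We first show that there
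\begin{equation}\label{E:sep}
\nabla^2(G^{-1})(X,F)=0\qquad\text{for }X\in\Delta,\ F\in\HH_0 .
\end{equation}
At a good point write $\ft=\ft_0\oplus\ft'$, and let $W\in\ft_0$, $W'\in\ft'$. Then $A_WX=A_{W'}F=0$, and $A_{W'}X$ is vertical. The pairs $(W,W')$, $(F,X)$, $(W,X)$ and $(F,W')$ span planes of curvature zero. This holds for the first because $K_\alpha\le K_\beta$, for the second by O'Neill's formula, and for the last two by \eqref{E:diff}. By \eqref{E:zero}, the unnormalized curvature of $(W+F,W'+X)$ is $2\<R(W,W')X+R(W,X)W',F\>$. This is odd in $X$, so it vanishes. With $\mu=\<A_WF,A_{W'}X\>$, equation \eqref{E:kill} gives $\<R(X,W)W',F\>=-\mu$, and then $\nabla^2G(X,F)(W,W')=4\mu$. It also shows that $\nabla^2G(X,F)$ vanishes on $\ft_0$ and on $\ft'$. Therefore
\[
\nabla^2G(X,F)=(XG)G^{-1}(FG)+(FG)G^{-1}(XG),
\]
which is \eqref{E:sep}.

At a good point of $O\setminus\overline{O_4}$ we have $\Delta\subset\beta(\ft,\ft)$. By Lemma \ref{L:geod}, a geodesic through it tangent to $\Delta$ must therefore reach $\overline{O_4}\cap O$. Up to that time $\Omega$ is parallel along it. Hence \eqref{E:Y} holds on all of $O$.

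On a local quotient, put $\kappa=\<\nabla_YY,\cdot\>$. The field $Y$ is proportional to a non-zero Killing field $L$ preserving $\Omega$ and $G$ if and only if
\[
\nabla Y\text{ is skew on }Y^\perp,\qquad d\kappa=0,\qquad d(\iota_Y\Omega)=\kappa\wedge\iota_Y\Omega,\qquad Y(G^{-1})=0 .
\]
In that case $L=hY$, where $d\log h=-\kappa$. By Step 1 these equations hold on a dense subset of $O_4$, and so on $\overline{O_4}\cap O$. By Remark \ref{R:leaves} and \eqref{E:sep}, they propagate along the above geodesics, so they hold on $O$.

Adding to the horizontal lift of $L$ a $\ft$-valued primitive of $-\iota_L\Omega$ gives a Killing field on an open subset of $M$. Hence the germs of Killing fields which commute with $\ft$ and are tangent to $\VV+\R Y$ form a local system $\fg$ on $O$ of abelian algebras of dimension $k+1$. Their flows preserve $G$ and $\omega$, so each trajectory stays in a compact subset of $O$. On the universal cover of a component of $O$, these flows are therefore complete. In particular, a unit field in $\fg$ is cylindrical at any point near which it is parallel.

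\step{Step 3: the geodesics $\gamma_i$ from a point $x$ of type \textup{(I)} lie in $O$.}
By Lemma \ref{L:foot}(a), $G$ is non-decreasing along $\gamma=\gamma_i$, so $\gamma$ lies in $M_0$. Let $\ft_l$ be the plane with coordinates $x_l,y_l$. As $V_i$ has rank one, we may number the planes so that $V_i\in\ft_1$, $N_i=\pm X_1$ and $c_2,c_3\ne0$.

Let $W$ be a section of $\ft_2+\ft_3$, and let $X\in\{X_2,X_3\}$. By Lemma \ref{L:foot}(a), for $x'$ near $x$ the Killing field $W(x')$ is parallel along the geodesic $\gamma_i$ starting at $x'$. Let $J$ be the variation field of these geodesics, and $\dot W\in\ft$ the derivative of $W$, as $x'$ moves in the direction $X$. Lemma \ref{L:diff} with $\fk=\ft_1$ gives $J'(0)=\nabla_XN_i=0$. The gradient flow of $\rho_{V_i}$ shows that $|J|$ is non-decreasing, so $J$ is parallel by Lemma \ref{L:berger}. It is horizontal, because $\<J,V\>$ and the constant $\<J,V'\>-\<J',V\>$ vanish at $x$ for all $V\in\ft$.

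Since $W$, $J$ and $W+J$ are parallel Jacobi fields, \eqref{E:zero} gives $R(\dot\gamma,W)J=-R(\dot\gamma,J)W$. By the Bianchi identity, $R(J,W)\dot\gamma=2R(\dot\gamma,W)J$. Varying $A_W\dot\gamma=0$ gives $\nabla_{\dot\gamma}\dot W=-R(J,W)\dot\gamma$, while $\nabla_{\dot\gamma}(A_WJ)=R(\dot\gamma,W)J$. Hence
\[
P=2A_WJ+\dot W
\]
is parallel along $\gamma$. For $V\in\ft$, the function $\<W,V\>$ is constant along each geodesic of the variation, and so is its variation $\<P,V\>$. As $G$ is non-decreasing, the length of the vertical part of $P$ is non-increasing. So $|\omega_WJ|$ is non-decreasing.

It follows that $\dim\omega(\ft)\ge2$ along $\gamma$. At a first point of $\gamma$ outside $O$, condition \eqref{E:Y} would still hold by continuity. But independent elements of $\HH\wedge Y$ do not commute, so there is no such point.

\step{Step 4: the contradiction.}
The flow of $\pm E_0$ preserves volume and the set on which $E_0$ is defined. By Poincar\'e's theorem, we may choose a good point $x$ there at which $\pm E_0$ are recurrent. By Step 3, $\fg$ extends along each of $\gamma_1,\dots,\gamma_\nu$. Intersecting the $\nu$ hyperplanes of Lemma \ref{L:foot}(b), we find a unit field $E\in\fn\oplus\R E_0$ whose extension along each $\gamma_i$ is parallel near $\gamma_i$. By Proposition \ref{P:good}(c), $E\notin\fn$. The vector $E(x)$ is cylindrical by Step 2. It is recurrent, since its flow differs from that of a multiple of $E_0$ by a one-parameter subgroup of $\T$.

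Let $f$ be the concave function given by Lemma \ref{L:cyl} on the component containing $E(x)$. It is invariant under $\T$ and the flow of $E$, it is defined near each $\gamma_i$, and $|\nabla f|=1$ almost everywhere. At almost every good point near $x$, \eqref{E:concave} and Lemma \ref{L:foot}(c) give $\<\nabla f,\beta(W)\>\ge0$ for all $W$. So $\nabla f$ is normal to $X_1,\dots,X_{d-1}$. It is also normal to $\VV+\R E=\VV+\R Y$, which is absurd.
\end{proof}

\section{Points of types (II), (III) and (IV)}\label{S:rest}

Let $\fh\subset\so(\HH)$ be spanned at each point by the components of $\Omega$ and of the $\nabla_X\Omega$. By Lemma \ref{L:diff}, $\fh$ is abelian at good points of types (II) and (IV), and lies in $\so(\HH_0)$ at those of type (III).

\begin{lem}\label{L:four}
The space $\fh$ is abelian everywhere, $d=4$, there is a good point of type \textup{(IV)}, and $M_0=M$.
\end{lem}

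\begin{proof}
On the open set where $\fh$ is not abelian, its support has dimension three. The complement $\Delta\ne0$ is balanced at good points, hence parallel. By Remark \ref{R:leaves}, this set is empty.

The set $M\setminus M_0$ has codimension at least four, so $M_0$ is simply connected. Since $\theta$ has non-zero periods along circle orbits, $\Omega\not\equiv0$. The support of $\omega$ has even dimension, at most four. On any open set where it is a plane, $\fh$ is one-dimensional at good points, so this plane is parallel. If the dimension were never four, Remark \ref{R:leaves} would show that $\beta(\ft,\ft)$ has codimension at least $d-2\ge2$ at some good point, contradicting Theorem \ref{T:bound}. So type (IV) occurs. Applying Remark \ref{R:leaves} to the set where the support has dimension four gives $d=4$.

If $M_0\neq M$, the slice theorem gives a point with one-dimensional isotropy group. Its identity component acts on the slice $\C^2\oplus\R$ with two non-zero weights. Rescale the metric at this point. In the limit, a component of $\Omega$ converges smoothly to the curvature form of the linear circle action on $\C^2\setminus\{0\}$. This is a non-zero two-form on a three-dimensional cone, and its kernel is radial. As the radial line is not parallel, the form does not commute with all of its covariant derivatives. This contradicts the first assertion.
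\end{proof}

\begin{proof}[Proof of Theorem \ref{T:codim}]
By Lemma \ref{L:four}, $M/\T$ is a closed four-dimensional orbifold and $k=6$.

\step{Step 1: a closed surface in $M/\T$.}
On an open, dense subset of $\{\Omega\ne0\}$, the local quotients are products of two surfaces, and $\Omega=w_1\mathrm{vol}_1+w_2\mathrm{vol}_2$ with $\ft$-valued functions $w_i$. This splitting extends smoothly, and hence as a parallel one, to all of $\{\Omega\ne0\}$. Indeed, near a point where the support is a plane, one factor is the eigenplane for the largest singular value of a component of $\Omega$. Near any other point, both surfaces have curvature bounded away from zero by O'Neill's formula. The image of the curvature operator is then a smooth field of planes, whose only decomposable lines are spanned by $\mathrm{vol}_1$ and $\mathrm{vol}_2$.

Fix a good point $x$ of type (IV), and let $\Sigma$ be the leaf tangent to $\HH_1$ through its image. Since $w_2\neq0$ is locally constant along $\Sigma$, this is a complete, totally geodesic two-orbifold. Its curvature is non-negative, and positive at $x$.

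Suppose that $\Sigma$ is not compact. Choose a divergent sequence $z_l\in\Sigma$ whose tangent planes converge in $M/\T$. Fix a large $l$ and a path in $\Sigma$ from $z_l$ to $x$. Nearby leaves are equidistant, so for $l'>l$ the parallel path starting at $z_{l'}$ ends close to $x$. Thus $\Sigma$ contains infinitely many disjoint discs of definite size and definite positive curvature, contradicting the Cohn-Vossen inequality. So $\Sigma$ is compact. After passing to a double cover it is oriented, and $b_1(\Sigma)=0$.

\step{Step 2: Killing fields parallel along $\Sigma$.}
The forms $\xi\in\ft^*$ with $\int_\Sigma\xi\Omega=0$ form a rational subspace $\Xi$ of dimension at least five. For rational $0\neq\xi\in\Xi$, let $\T_\xi$ be the subtorus with Lie algebra $\ker\xi$. Let $P_\xi$ be the closed three-orbifold over $\Sigma$ in $M/\T_\xi$. Its second fundamental form vanishes whenever one argument is horizontal. By the Gauss equation, its sectional curvatures agree with those of $M/\T_\xi$, and so are non-negative.

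Since $\xi\Omega$ is exact on $\Sigma$, there is a harmonic form $\xi\theta+\<L_\xi,\cdot\>$ on $P_\xi$, where $L_\xi$ is a vector field on $\Sigma$. By Bochner's theorem, its dual $G^{-1}\xi+L_\xi$ is parallel. Hence $L_\xi$ is a Killing field, and $G^{-1}(\xi,\xi)+|L_\xi|^2$ is constant. The Killing field $L_\xi$ is determined by $d\<L_\xi,\cdot\>=-\xi\Omega$, so it depends linearly on $\xi$. Planes in $P_\xi$ containing the parallel field have curvature zero, so O'Neill's formula for $M\to M/\T_\xi$ gives
\begin{equation}\label{E:oneill}
\<A_WX,\ G^{-1}\xi+L_\xi\>=0\qquad\text{for }W\in\ker\xi,\ X\in T\Sigma .
\end{equation}
These identities extend to all $\xi\in\Xi$ by continuity.

Taking $X=L_\xi$ in \eqref{E:oneill} and using $L_\xi|L_\xi|^2=0$, we find $L_\xi(G^{-1}\xi)=0$. For all $\eta\in\Xi$, therefore,
\[
L_\eta|L_\xi|^2=-2L_\xi\<L_\xi,L_\eta\>=2L_\xi\big(G^{-1}(\xi,\eta)\big)=0 .
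\]
A non-zero Killing field on $\Sigma$ has non-constant length, since $\Sigma$ is not flat. So the $L_\xi$ are all proportional, and $L_\xi=0$ on a subspace of dimension at least four. For such $\xi$, the function $G^{-1}(\xi,\xi)$ is constant and $\xi\Omega=0$ on $\Sigma$. By \eqref{E:oneill}, $V=G^{-1}\xi\in\ft$ is then constant along $\Sigma$, and $A_VX=0$ for all $X\in T\Sigma$.

\step{Step 3: the contradiction.}
Since $\dim\ft_1=3$ and $k=6$, some such $V\ne0$ lies in the summand $\ft_1$ at $x$. Then $\alpha(V,\ft)$ both lies in and is normal to $\HH_1$, so $V\in\ker\alpha=\fn$. Let $i$ be the least index with $\xi_i(V)\ne0$. Then $N_i\in\beta(V,\ft)\subset\HH_1$, so $V$ is parallel along the complete geodesic extending $\gamma_i$. By Lemma \ref{L:cone}, $V$ is parallel near the endpoint of $\gamma_i$. By Proposition \ref{P:good}(c), so is $V_i$. This is impossible, because the endpoint lies in $\partial C_{V_i}$.
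\end{proof}

\section{The equivariant classification}\label{S:class}

We use two known results about effective, isometric torus actions on closed, simply connected, non-negatively curved manifolds.

\begin{thm}[{\cite{Sp}; see \cite[Section 2]{DES}}]\label{T:cyclic}
A codimension-two component of the fixed-point set of a circle has cyclic fundamental group.
\end{thm}

\begin{thm}[{\cite{ES}; see also \cite{Wi2}}]\label{T:ES}
An isotropy-maximal action is equivariantly diffeomorphic to a linear action on some $\mathcal Z/\T^m$, where $\mathcal Z$ is a product of spheres of dimension at least three. For $n\le9$, every action of rank $\lfloor2n/3\rfloor$ is isotropy-maximal.
\end{thm}

\begin{proof}[Proof of Theorem \ref{A}]
The bound is Theorem \ref{T:bound}. Let $k=\lfloor2n/3\rfloor$. We show by induction on $n$ that the action is isotropy-maximal.

By Theorem \ref{T:ES}, we may assume that $n\ge10$, so that $d\ge4$. Theorem \ref{T:codim} gives a circle with a fixed-point component $F$ of codimension two. A Killing field vanishing on $F$ is determined by its rotation of one normal plane. So $\ft$ restricts to an algebra $\ft_F$ of dimension $k-1$ on $F$. By Theorem \ref{T:cyclic} and the splitting theorem, the universal cover of $F$ is isometric to $\R^\epsilon\x F'$, where $\epsilon\in\{0,1\}$ and $F'$ is closed, simply connected and non-negatively curved.

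The projection of $\ft_F$ to the Killing fields of $F'$ generates a group whose closure is a torus, with Lie algebra $\ft'$ of dimension $k'\ge k-1-\epsilon$. On the other hand,
\[
2\dim F'-3(k-1-\epsilon)=2n-3k-1+\epsilon\le2 .
\]
Theorem \ref{T:bound} therefore gives $k'=k-1-\epsilon=\lfloor\frac23\dim F'\rfloor$, and so $\ft_F=\R^\epsilon\oplus\ft'$. By induction, a subspace of $\ft'$ of dimension $\dim F'-k'=d-1$ vanishes at some point. Its preimage in $\ft$ has dimension $d$ and vanishes at a point of $F$, as required.

By Theorem \ref{T:ES}, the action is equivalent to a linear one on some $\mathcal Z/\T^m$. A factor $\sph^{2l}$ of $\mathcal Z$ contributes $l\ge2$ to $2n-3k$, a factor $\sph^{2l-1}$ contributes $l-2$, and the quotient contributes $m$. Since $2n-3k\in\{0,1,2\}$, this leaves exactly the manifolds listed in the theorem.
\end{proof}

\begin{rem}\label{R:smooth}
For $n\ge10$, Corollary \ref{B} cannot be extended to all smooth actions as in \cite{GK}. Let $W$ be a compact, contractible $d$-manifold whose boundary is not simply connected. Such manifolds exist for $d\ge4$. By the $h$-cobordism theorem, $S=\partial(W\x D^2)$ is a standard sphere, and rotation of $D^2$ gives a circle action on it with fixed-point set $\partial W$.

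For any action in Theorem \ref{A} of rank $\lfloor 2n/3\rfloor$, an orbit with circle isotropy has a neighbourhood $\T^{k-1}\x D^{d+1}$. Replace $D^{d+1}$ by the complement in $S$ of an invariant open disc about a fixed point. The manifold is unchanged, but a facet of the orbit space is no longer simply connected. By Theorem \ref{A}, the new action preserves no metric of non-negative curvature.
\end{rem}

\begin{thebibliography}{GKR}

\bibitem[Ba]{Ba} V. Bangert, \emph{Analytische Eigenschaften konvexer Funktionen auf Riemannschen Mannigfaltigkeiten}, J. Reine Angew. Math. 307/308 (1979).

\bibitem[Bar]{Bar} S. Bartel, \emph{Maximal symmetry rank and almost non-negative curvature in low dimensions}, arXiv:2609.19110.

\bibitem[BCR]{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, 1998.

\bibitem[CG]{CG} J. Cheeger and D. Gromoll, \emph{On the structure of complete manifolds of nonnegative curvature}, Ann. of Math. 96 (1972).

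\bibitem[DES]{DES} Z. Dong, C. Escher and C. Searle, \emph{Almost isotropy-maximal manifolds of non-negative curvature}, Trans. Amer. Math. Soc. 377 (2024).

\bibitem[ES]{ES} C. Escher and C. Searle, \emph{Torus actions, maximality, and non-negative curvature}, J. Reine Angew. Math. 780 (2021).

\bibitem[Fl]{Fl} L. Florit, \emph{On submanifolds with nonpositive extrinsic curvature}, Math. Ann. 298 (1994).

\bibitem[FZ1]{FZ1} L. Florit and F. Zheng, \emph{On nonpositively curved Euclidean submanifolds: splitting results}, Comment. Math. Helv. 74 (1999).

\bibitem[FZ2]{FZ2} L. Florit and F. Zheng, \emph{On nonpositively curved Euclidean submanifolds: splitting results II}, J. Reine Angew. Math. 508 (1999).

\bibitem[Fu]{Fu} H. Furstenberg, \emph{Recurrence in Ergodic Theory and Combinatorial Number Theory}, Princeton University Press, 1981.

\bibitem[GG]{GG} F. Galaz-Garc\'ia, \emph{A note on maximal symmetry rank, quasipositive curvature, and low dimensional manifolds}, arXiv:1201.1312.

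\bibitem[GK]{GK} F. Galaz-Garc\'ia and M. Kerin, \emph{Cohomogeneity-two torus actions on non-negatively curved manifolds of low dimension}, Math. Z. 276 (2014).

\bibitem[GKR]{GKR} F. Galaz-Garc\'ia, M. Kerin and M. Radeschi, \emph{Torus actions on rationally elliptic manifolds}, Math. Z. 297 (2021).

\bibitem[GGS]{GGS} F. Galaz-Garc\'ia and C. Searle, \emph{Low-dimensional manifolds with non-negative curvature and maximal symmetry rank}, Proc. Amer. Math. Soc. 139 (2011).

\bibitem[GS]{GS} K. Grove and C. Searle, \emph{Positively curved manifolds with maximal symmetry-rank}, J. Pure Appl. Algebra 91 (1994).

\bibitem[Mo]{Mo} J. D. Moore, \emph{Submanifolds of constant positive curvature I}, Duke Math. J. 44 (1977).

\bibitem[Mou]{Mou} L. Mouill\'e, \emph{Local symmetry rank bound for positive intermediate Ricci curvatures}, Geom. Dedicata 216 (2022).

\bibitem[Pe]{Pe} A. Petrunin, \emph{Semiconcave functions in Alexandrov's geometry}, Surv. Differ. Geom. 11, International Press, 2007.

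\bibitem[Ra]{Ra} R. Rado, \emph{A theorem on independence relations}, Quart. J. Math. 13 (1942).

\bibitem[Sp]{Sp} W. Spindeler, \emph{$S^1$-actions on $4$-manifolds and fixed point homogeneous manifolds of nonnegative curvature}, Ph.D. thesis, M\"unster, 2014.

\bibitem[Wi1]{Wi1} M. Wiemeler, \emph{Torus manifolds and non-negative curvature}, J. Lond. Math. Soc. 91 (2015).

\bibitem[Wi2]{Wi2} M. Wiemeler, \emph{Smooth classification of locally standard $T^k$-manifolds}, Osaka J. Math. 59 (2022).

\end{thebibliography}

\end{document}
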